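\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lie}{{\mathcal L}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Symmetries of collapsed ancient solutions]
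{On the symmetries of collapsed type-I ancient Ricci flow solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a collapsed type-I ancient Ricci flow solution on a closed
manifold is invariant, on a finite cover, under a circle action without
fixed points. No symmetry and no sign of the curvature are assumed.
In the simply-connected case we give a sharp bound on the exponent of collapse
in terms of the center of the isometry group. When the isometry group is
finite or semisimple, we obtain a uniform noncollapsing estimate.
\end{abstract}

\maketitle

\section{Introduction}

A type-I ancient solution on a closed connected $n$-manifold $M$ is a Ricci
flow $\{g(t)\}_{t \in (-\infty,0)}$ for which there is a $K < \infty$ with
$|t| \, \|\Riem(g(t))\|_\infty \le K$ whenever $t \le -1$. Its scale-invariant
volume is
\begin{equation}
v(t) = |t|^{-n/2} \, \vol(M,g(t)).
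\end{equation}
We call the solution {\em collapsed} if
$\liminf_{t \to -\infty} v(t) = 0$. Throughout the paper $n \ge 3$.

Much is known in the noncollapsed case. The blowdown limits are shrinking
solitons \cite{Naber,Perelman}, and under suitable positivity assumptions the
solutions have been classified \cite{LR,Ni}. In three dimensions the
classification of noncollapsed ancient solutions extends to those of type II
\cite{Brendle,BDS}.

Collapsed solutions are less understood. The basic example is a flow of
Berger metrics on $S^3$. As $t \to -\infty$, the base $S^2$ grows like
$|t|^{1/2}$ while the Hopf fibers keep a bounded length. Many other examples
have been constructed on torus bundles \cite{BKN,LW,PS}. Each of them is
invariant under a torus that acts in the collapsing directions, and this
raises the question of whether such a symmetry is forced. The theory of
Cheeger, Fukaya and Gromov \cite{CFG} gives an approximate symmetry at each
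very negative time, but it may change with the time and it need not
preserve any of the metrics $g(t)$.

Krishnan, Pediconi and Sbiti \cite{KPS} answered the question for
homogeneous solutions, which are always of type I \cite{BLS}. They showed that
a collapsed one has an additional torus of isometries. See \cite{KP} for recent
work on the blowdowns of homogeneous solutions. Related results in low
dimensions are the classification of ancient solutions on closed surfaces
\cite{DHS} and the $O(2)$-symmetry of three-dimensional steady gradient
solitons \cite{Lai}. To our knowledge the question was open for
inhomogeneous type-I solutions, even on $S^3$. We answer it in all dimensions.

The isometry group of $g(t)$ is independent of $t$ \cite{Kotschwar}. Let
$Z(M)$ be the largest connected central subgroup of its identity component.
This is a torus, possibly trivial.

\begin{theorem} \label{intro1}
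Let $g(\cdot)$ be a collapsed type-I ancient solution on a closed manifold
$M$. Then $M$ has a finite cover $M'$ with a circle action that has no fixed
points and is isometric for the lift of every $g(t)$. The circle can be
chosen in $Z(M')$.
\end{theorem}

In the homogeneous case the circle commutes with the transitive group, so
it is a symmetry of the kind found in \cite{KPS}. The type-I hypothesis
cannot be replaced by a uniform curvature bound; see Example \ref{k3}.

If $M$ is simply-connected then the rate of collapse also controls the
number of symmetries.

\begin{theorem} \label{intro2}
Let $g(\cdot)$ be a type-I ancient solution, with constant $K$, on a closed
simply-connected $n$-manifold $M$. Put $k = \dim Z(M)$. \\
1. If $k = 0$ then $\liminf_{t \to -\infty} v(t) \ge v_0$, where $v_0 > 0$
depends only on $n$ and $K$. \\
2. In all cases,
\begin{equation} \label{exponent}
\liminf_{t \to -\infty} \frac{\log \vol(M,g(t))}{\log |t|} \ge \frac{n-k}{2}.
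\end{equation}
\end{theorem}

Equality holds in (\ref{exponent}) for products of Berger solutions. By part 1,
for given $n$ and $K$ only finitely many simply-connected manifolds carry a
solution with finite or semisimple isometry group. In three dimensions we
deduce that a type-I ancient solution on $S^3$ is either round or invariant
under the circle action of a Seifert fibration.

Our setting mirrors that of Lott's work on type-III solutions \cite{Lott}.
He views the rescalings $g_s(t) = s^{-1} g(st)$ as an orbit of an
$\R^+$-action on a space of flows, compactified by flows on \'etale groupoids.
The groupoids are built from balls in tangent spaces, so no injectivity radius
bound is needed, and those in the boundary carry a nilpotent sheaf of Killing
fields. We consider the same rescalings at negative times and show that the orbit
itself, and not just its limit, has Killing fields.

To do so we attach to a metric $g$ a number $Q(g) \in (0,1]$. It is a
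normalized product of the small {\em nonzero} singular values of the operator
$V \mapsto \Lie_V g$. When $|t|$ is halved, $Q$ grows by at most a fixed
factor. Near the boundary it instead drops by a large factor, unless the
approximate symmetry is conjugate to an exact one. Since $Q$ is positive
and the solution has an infinite past, the drop cannot occur at every step.
The reason for taking a product is that the collapsing directions may vary with
time. The product registers a gain in any one direction, so we never have to
compare the approximate symmetries at different times.

Two of the tools are borrowed. Evolving approximate Killing fields by a
heat equation, so that their Lie derivatives solve the Lichnerowicz equation,
is Brendle's method in \cite{Brendle}. The gauge condition of Lemma
\ref{gauge} is a variant of Ebin's slice \cite{Ebin}.

Here is the plan of the paper. Section \ref{ancient} contains general facts
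about type-I ancient solutions. In Section \ref{short} we extract torus
actions with short orbits from a collapsed limit. In Section \ref{killing} we
define $Q$ and prove its contraction property. In Section \ref{proofs} we prove
the theorems and give examples.

\section{Type-I ancient solutions} \label{ancient}

In this section we bound the geometry of the rescaled metrics and show that
$v$ is almost monotone. We then record two consequences of the maximum principle
and show that $\pi_1(M)$ is virtually nilpotent.

\subsection{Rescaled metrics} \label{rescaled}

Let $g(\cdot)$ be a type-I ancient solution. For $j \in \Z^+$ put
\begin{equation}
g_j = 2^{-j} \, g(-2^j).
\end{equation}
Then $\vol(M,g_j) = v(-2^j)$. The Ricci flow starting from $g_{j+1}$ reaches
$\frac12 g_j$ at time $\frac12$. By Shi's estimates \cite{Shi} there are numbers
$A_l$, depending only on $n$, $K$ and $l$, so that
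$|\nabla^l \Riem| \le A_l$ along each of these flows.

The distance distortion estimate \cite[Lemma 8.3]{Perelman} gives
\begin{equation} \label{distortion}
d_{g(t)} \le d_{g(-1)} + C(n,K) \, |t|^{1/2}, \qquad t \le -1,
\end{equation}
on $M$ and on all of its covers. Hence there is a $D = D(n,K)$ so that
$\diam(M,g(t)) \le D |t|^{1/2}$ for all sufficiently negative $t$. The same
holds on each finite cover.

Hereafter a metric on a closed connected $n$-manifold is called {\em bounded} if
its diameter is at most $D$ and $|\nabla^l \Riem| \le A_l$ for all $l$.
Thus $g_j$ is bounded for large $j$. Unless we say otherwise, constants depend
only on $n$, $D$ and $\{A_l\}$, and so only on $n$ and $K$.

\begin{lemma} \label{monotone}
If $t \le t'$ are sufficiently negative then $v(t) \le C \, v(t')$. In
particular, a collapsed solution has $\lim_{t \to -\infty} v(t) = 0$.
\end{lemma}
\begin{proof}
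Put $h = |t|^{-1} g(t)$, and let $m$ be its Riemannian measure normalized to
have mass one. Perelman's entropy is
\[
\mu(g(t),|t|) = \log v(t) - c_n + \inf_{\int \phi^2 dm = 1}
\int_M \left( 4|\nabla \phi|^2 + R_h \phi^2 - \phi^2 \log \phi^2 \right) dm .
\]
Taking $\phi = 1$ bounds the infimum from above. The curvature and diameter
bounds give a uniform Sobolev inequality for $m$ \cite{SC}. With Jensen's
inequality this yields
\[
\int \phi^2 \log \phi^2 \, dm \le \frac{n}{2} \log \left( C + C \int
|\nabla \phi|^2 \, dm \right),
\]
which bounds the infimum from below. So
\begin{equation} \label{entropy}
|\mu(g(t),|t|) - \log v(t)| \le C.
\end{equation}
As $\mu(g(t),|t|)$ is nondecreasing in $t$ \cite[Section 3]{Perelman}, the
lemma follows.
\end{proof}

\subsection{Killing fields, closed forms and the fundamental group}

\begin{lemma} \label{maxprinciple}
1. If $X$ is a Killing field then $\sup_M |X|_{g(t)}$ is nonincreasing in
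$t$. \\
2. If $\omega$ is a closed $1$-form and $t \le -1$ then there is a closed form
$\omega'$ cohomologous to $\omega$ with
$\sup_M |\omega'|_{g(-1)} \le \sup_M |\omega|_{g(t)}$. \\
3. The group $\pi_1(M)$ has a nilpotent subgroup of finite index.
\end{lemma}
\begin{proof}
For part 1, Bochner's formula gives
$(\partial_t - \triangle)|X|^2 = -2|\nabla X|^2$. For part 2, evolve $\omega$
by the Hodge heat equation, starting at time $t$. It stays closed, its class is
unchanged, and $(\partial_t - \triangle)|\omega|^2 = -2|\nabla \omega|^2$.

For part 3, an ancient solution on a closed manifold has nonnegative scalar
curvature. So $\vol(M,g(t)) \ge \vol(M,g(-1))$ for $t \le -1$. Fix $p$ in the
universal cover. Given a large $r$, put $t = -r^2$ and let $F$ be the Dirichlet
domain at $p$ for $g(t)$. If $d_{g(-1)}(p,\gamma p) \le r$ then by
(\ref{distortion}), $\gamma F$ lies in the $g(t)$-ball of radius $Cr$ around $p$.
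This ball has volume at most $Cr^n$. Hence there are $O(r^n)$ such elements
$\gamma$, and Gromov's theorem on polynomial growth \cite{Gromov} applies.
\end{proof}

\section{Short torus actions} \label{short}

In this section we define the approximate symmetries that we will use. We
recall the structure of a collapsed limit and show that a collapsed ancient
solution has such approximate symmetries on a fixed finite cover.

\subsection{Definitions}

Suppose that $T = \R^k/\Z^k$, with $k \ge 1$, acts smoothly on $M$ with finite
kernel. Then $k \le n$. We identify elements of $\R^k$ with vector fields on
$M$, and write $X_1, \ldots, X_k$ for the standard basis. A vector field has
{\em period one} if its time-one flow is the identity.

\begin{definition}
The action is {\em $\epsilon$-short} for a metric $g$ if \\
1. $\sup_M |X_a|_g \le \epsilon$ for $1 \le a \le k$, and \\
2. There is a smooth $T$-invariant metric $g'$ with
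$\|g' - g\|_{C^{20}(g)} \le \epsilon$. \\
It is {\em exact} for $g$ if there is a $C^1$-diffeomorphism $\psi$ of $M$
so that $\psi^* g$ is $T$-invariant and $\frac12 g \le \psi^* g \le 2g$.
\end{definition}

The number $20$ is just a convenient choice. An exact action is conjugate by
$\psi$ to an action by isometries of $g$. The latter is automatically smooth,
and its generators satisfy $\sup |\psi_* X|_g \le 2 \sup |X|_g$.

We write $\Av$ for the operation of averaging a tensor field over $T$.

\begin{lemma} \label{basic}
Let $g$ be bounded and let $\epsilon$ be sufficiently small. \\
1. For an $\epsilon$-short action and a tensor field $S$ of rank at most two,
\begin{equation} \label{poincare}
\|S - \Av S\|_{C^0} \le C \epsilon \|S\|_{C^1}, \qquad
\|S - \Av S\|_{L^2} \le C \epsilon \|S\|_{H^1},
\end{equation}
where the norms are those of $g'$. \\
2. Let $X \neq 0$ be a Killing field of $g$ with period one and
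$\sup |X| \le 2\epsilon$. Then $X$ has no zeros and commutes with all Killing
fields of $g$.
\end{lemma}
\begin{proof}
A Killing field $X$ restricts to a Jacobi field on each geodesic. Taylor's
formula on geodesics of length one therefore gives
\begin{equation} \label{jacobi}
\sup |\nabla X| \le C \sup |X|
\end{equation}
whenever the curvature is bounded. Applying this to $g'$, we get
$|\Lie_{X_a} S| \le C\epsilon (|S| + |\nabla' S|)$. If $\varphi_u$ denotes the
action of $u \in [0,1]^k$ then
$\varphi_u^* S - S = \sum_a u_a \int_0^1 \varphi_{su}^* \Lie_{X_a} S \, ds$.
The maps $\varphi_{su}$ are isometries of $g'$, so part 1 follows by
integrating over $u$.

For part 2, at a zero of $X$ the skew-symmetric map $\nabla X$ has eigenvalues
in $2\pi i \Z$. By (\ref{jacobi}) they vanish, which would force $X = 0$.
Similarly, $\operatorname{ad} X$ is a semisimple operator on the space of Killing
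fields, with eigenvalues in $2\pi i \Z$. By (\ref{jacobi}),
$\sup |[X,X']| \le C\epsilon \sup |X'|$ for each Killing field $X'$.
So $\operatorname{ad} X = 0$.
\end{proof}

\subsection{Collapsed limits}

We describe a collapsing sequence through its frame bundles, whose limit is the
manifold $Y$ below. The following theorem is due to Fukaya \cite{Fukaya} and
Cheeger-Fukaya-Gromov \cite[Sections 2--4 and Appendix 1]{CFG}.

\begin{theorem} \label{cfg}
Let $(M_i,h_i)$ be oriented $n$-manifolds with bounded metrics and
$\vol(M_i,h_i) \to 0$. Let $P_i$ be the bundle of oriented orthonormal frames,
with its usual metric. After passing to a subsequence, there are a closed
connected Riemannian $\SO(n)$-manifold $Y$ and equivariant fiber bundles
$f_i : P_i \to Y$ so that \\
1. The maps $f_i$ are Riemannian submersions up to a factor tending to one.
The intrinsic diameters of the fibers tend to zero, and their second
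fundamental forms are uniformly bounded. \\
2. The fibers are nilmanifolds $\Lambda_i \backslash N_i$ of positive
dimension, with $N_i$ simply-connected. The structure group and $\SO(n)$ act on
them by affine maps. \\
3. There is an $\SO(n)$-invariant metric $h_i'$ on $P_i$ for which the local
fiberwise actions of $N_i$ are isometric. Its difference from the usual metric
tends to zero in every $C^l$-norm. \\
4. The sheaf of vector fields that generates these local actions descends,
injectively, to a sheaf of Killing fields for the quotient of $h_i'$ on $M_i$.
\end{theorem}

Let $L_i$ be the local system on $Y$ whose stalk is the center of the fundamental
group $\Lambda_i$ of the fiber. It is a lattice in the center of $N_i$, so a local
section is a Killing field $X$ of $h_i'$ with period one. The pullback
$f_i^* L_i$ is $\SO(n)$-equivariant and hence descends to $M_i$. We need two
facts about the lengths of sections.

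First, $|X|$ is constant along the fibers. If $w$ is normal to a fiber then
$\frac12 w(|X|^2) = - \langle \nabla_X X, w \rangle$. The bound on the second
fundamental form gives
\begin{equation} \label{loglip}
|\nabla \log |X|| \le \text{const.},
\end{equation}
uniformly in $i$ and $X$.

Second, each stalk contains a nonzero element whose length is $o(1)$ as
$i \to \infty$. Indeed, the fibers have bounded curvature, so the structure
constants of $N_i$ in an orthonormal basis are bounded. As the fibers have small
diameter, $\Lambda_i$ is generated by elements whose logarithms have length
$o(1)$. A nontrivial iterated commutator of these generators, with as many
entries as possible, is central and has a logarithm of length $o(1)$. If $N_i$
is abelian then the fiber is a flat torus of small diameter, and the stalk has
a basis of length $o(1)$.

In the simply-connected case it is well known that one obtains a torus action
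\cite{PRT,Rong}. We include the argument in order to keep track of the volume.

\begin{proposition} \label{simplyconnected}
Suppose that the manifolds $M_i$ in Theorem \ref{cfg} are simply-connected.
After passing to a subsequence, there are $k' \ge 1$, $c > 0$,
$\epsilon_i \to 0$ and $\epsilon_i$-short actions of $\R^{k'}/\Z^{k'}$ on
$(M_i,h_i)$ with
\begin{equation} \label{volume}
\vol(M_i,h_i) \ge c \left( \min_{X \in \Z^{k'} - \{0\}} \ \sup_{M_i} |X|_{h_i}
\right)^{k'}.
\end{equation}
The constant $c$ may depend on the subsequence.
\end{proposition}
\begin{proof}
Since $\pi_1(P_i)$ is finite, the image of $\pi_2(Y)$ has finite index in
$\Lambda_i$. A torsion-free nilpotent group that is virtually abelian is
abelian. So the fibers are tori, of dimension $k' = \dim P_i - \dim Y$.

As $M_i$ is simply-connected, $f_i^* L_i$ is trivial. Choose a basis of sections
having length $o(1)$ at one point. By (\ref{loglip}) and the diameter bound they
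have length $o(1)$ everywhere. They descend to generators of an
$\epsilon_i$-short action on $M_i$.

Let $\lambda$ be the minimum in (\ref{volume}). By (\ref{loglip}), on every fiber
each nonzero lattice vector has length at least a fixed multiple of $\lambda$.
By Minkowski's theorem, each fiber has volume at least a fixed multiple of
$\lambda^{k'}$. Now apply the coarea formula to $f_i$, and use
$\vol(P_i) = \vol(\SO(n)) \vol(M_i)$.
\end{proof}

For a general fundamental group the monodromy of $L_i$ could be infinite, as it
is for collapsing $\operatorname{Sol}$-manifolds. An ancient solution rules
this out.

\begin{proposition} \label{cover}
Let $g(\cdot)$ be a collapsed type-I ancient solution on $M$. Then $M$ has a
finite cover $M'$ so that for each $\epsilon > 0$ and all sufficiently large
$j$, there is an $\epsilon$-short circle action on $(M',g_j)$.
\end{proposition}
\begin{proof}
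By Lemma \ref{maxprinciple} we can assume that $M$ is oriented and that
$\pi_1(M)$ is nilpotent. There is a number $b = b(n)$ that bounds the order of
every finite subgroup of $\GL(k,\Z)$ with $k \le n(n+1)/2$. Let $M'$ correspond
to the intersection of the subgroups of $\pi_1(M)$ with index at most $b$.
This is a finite normal cover, say of degree $d$.

It suffices to treat a subsequence of any given sequence $j_i \to \infty$.
By Lemma \ref{monotone} we can apply Theorem \ref{cfg} to $(M,g_{j_i})$.

We claim that $\pi_1(Y)$ is finite. It is a quotient of $\pi_1(P_i)$, which is a
central extension of $\pi_1(M)$. So it is nilpotent. If it were infinite then
$Y$ would have a closed nonexact $1$-form $\beta$ with integer periods. Let
$\alpha_i$ be the $\SO(n)$-average of $f_i^* \beta$. These forms are closed,
nonexact and uniformly bounded, and they have integer periods. On the
fundamental vector fields $\alpha_i$ is constant and vanishes on commutators.
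As $\mathfrak{so}(n)$ is perfect, $\alpha_i$ is basic. It descends to a closed
nonexact form $\omega_i$ on $M$ with integer periods and
\[
\sup_M |\omega_i|_{g(-2^{j_i})} = O(2^{-j_i/2}).
\]
By Lemma \ref{maxprinciple}, the classes $[\omega_i]$ have representatives that
tend to zero uniformly with respect to $g(-1)$. This is impossible for nonzero
integral classes, which proves the claim.

Thus the monodromy group of $L_i$ has order at most $b$, and $L_i$ becomes
trivial on the frame bundle of $M'$. Choose a nonzero section $X$ there, with
length $o(1)$ at one point. By (\ref{loglip}) it has length $o(1)$ everywhere.
Its time-one flow is a deck transformation over $P_i$, so $d \cdot X$ has period
one. This field descends to the generator of the desired action on $M'$.
\end{proof}

\section{The Killing operator} \label{killing}

In this section we define $Q$. We show that a short action which is not exact
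produces an almost Killing field whose Lie derivative oscillates rapidly.
The heat flow damps this Lie derivative, and we conclude that $Q$ drops.
None of the constants depends on the injectivity radius.

We write $\|\cdot\|$ for the $L^2$-norm. For a symmetric $2$-tensor field $h$, put
\[
\|h\|_{-1} = \sup \{ \langle h, w \rangle \: : \:
\|w\|^2 + \|\nabla w\|^2 \le 1 \}.
\]

\subsection{Evolution of vector fields}

Let $\{g(t)\}_{t \in [0,1/2]}$ be a Ricci flow on a closed manifold, with
$|\nabla^l \Riem| \le A_l$ for all $l$. Given a smooth vector field $V$, solve
\begin{equation} \label{vectorheat}
\frac{\partial V}{\partial t} = \triangle V + \Ric(V)
\end{equation}
with initial value $V$. Let $UV$ be the solution at time $\frac12$.

\begin{lemma} \label{heat}
There are constants $C_1$ and $C$ so that
\begin{align}
\|UV - V\|_{g(0)} & \le C_1 \, \|\Lie_V g(0)\|, \label{move} \\
\|\Lie_{UV} \, g(1/2)\| & \le C \, \|\Lie_V g(0)\|_{-1} \le
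C \, \|\Lie_V g(0)\|. \label{smooth}
\end{align}
\end{lemma}
\begin{proof}
Put $h(t) = \Lie_{V(t)} g(t)$. The right-hand side of (\ref{vectorheat}) equals
$W = \dv h - \frac12 \nabla \Tr h$. The variation formula for the Ricci tensor
gives $-2 \Lie_V \Ric = \triangle_L h - \Lie_W g$, where $\triangle_L$ is the
Lichnerowicz Laplacian. Hence
\[
\frac{\partial h}{\partial t} = \Lie_W g - 2 \Lie_V \Ric = \triangle_L h
= \triangle h + \Riem * h.
\]
It follows that $\frac{d}{dt} \|h\|^2 \le -2\|\nabla h\|^2 + C\|h\|^2$, so
$\int_0^{1/2} \|\nabla h\|^2 \, dt \le C \|h(0)\|^2$. Since
$|\partial_t V| \le C |\nabla h|$ and the metrics $g(t)$ are uniformly
equivalent, we obtain (\ref{move}).

Next, let $w(t)$ solve the adjoint equation, with $w(1/2) = h(1/2)$. Then
$\langle h(t), w(t) \rangle$ is constant in $t$. In terms of
$\tau = \frac12 - t$, the equation has the form
$\partial_\tau w = \triangle w + \Riem * w$. Integration by parts gives
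\[
\frac{d}{d\tau} \|w\|^2 \le -2\|\nabla w\|^2 + C\|w\|^2, \qquad
\frac{d}{d\tau} \|\nabla w\|^2 \le C \left( \|w\|^2 + \|\nabla w\|^2 \right).
\]
By Gronwall's inequality, $\|w\|^2 + \tau \|\nabla w\|^2 \le C\|h(1/2)\|^2$. Thus
\[
\|h(1/2)\|^2 = \langle h(0), w(0) \rangle \le C \, \|h(0)\|_{-1} \, \|h(1/2)\|,
\]
which proves (\ref{smooth}).
\end{proof}

\subsection{Small singular values}

Fix $\theta = \min \left( 1, \frac{1}{2C_1} \right)$. For a metric $g$ on a closed
manifold we have
\begin{equation} \label{korn}
\frac12 \|\Lie_V g\|^2 = \|\nabla V\|^2 + \|\dv V\|^2 - \int_M \Ric(V,V).
\end{equation}
So the quadratic form $\|\Lie_V g\|^2$ has discrete spectrum relative to
$\|V\|^2$, with smooth eigenfields. Its kernel is the space of Killing fields.
Let $\sigma_1^2 \le \sigma_2^2 \le \ldots$ be its {\em positive} eigenvalues, with
multiplicity and with $\sigma_i > 0$.

\begin{definition}
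We put
\begin{equation}
Q(g) = \prod_{i=1}^\infty \min \left( 1, \frac{\sigma_i}{\theta} \right)
\in (0,1].
\end{equation}
Let $E(g)$ be the span of the eigenfields, including the Killing fields, whose
eigenvalue is less than $\theta^2$.
\end{definition}

Doubling the metric divides each $\sigma_i$ by $\sqrt{2}$. Hence
\begin{equation} \label{scale}
Q(2g) \le Q(g).
\end{equation}

\begin{lemma} \label{low}
If $g$ is bounded then $\dim E(g) \le C$. Also, if $W \in H^1$ is
$L^2$-orthogonal to $E(g)$ then $\|W\|_{H^1} \le C \|\Lie_W g\|$.
\end{lemma}
\begin{proof}
The second statement follows from (\ref{korn}) and
$\theta \|W\| \le \|\Lie_W g\|$. By (\ref{korn}) again,
$\|\nabla V\|^2 \le C\|V\|^2$ for $V \in E(g)$. The min-max principle and Kato's
inequality for heat kernels \cite{HSU} give
\[
\dim E(g) \le e^C \Tr e^{-\nabla^* \nabla} \le n \, e^C \Tr e^{\triangle},
\]
where the last trace is taken on functions. By \cite{LY} and volume comparison,
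the time-one scalar heat kernel is at most $C/\vol(M)$ on the diagonal.
\end{proof}

\subsection{A gauge for short actions}

Conjugating a short action by a small diffeomorphism can add a large error to
$\Lie_{X_a} g$. The next lemma removes this error.

\begin{lemma} \label{gauge}
Let $g$ be bounded and let $\epsilon$ be sufficiently small. Given an
$\epsilon$-short action with invariant metric $g'$, there is a
$C^3$-diffeomorphism $\psi$ of $M$ so that $\widehat{g} = \psi^* g$ satisfies
\begin{equation} \label{gaugeeqn}
\|\widehat{g} - g'\|_{C^2} \le C\epsilon, \qquad
\dv_{g'} \left( \Lie_{X_a} \widehat{g} \right) = 0 \quad (1 \le a \le k).
\end{equation}
\end{lemma}
\begin{proof}
We work in exponential charts, like those from which the groupoids of \cite{Lott} are built.
There is a uniform $r_0 > 0$ so that each exponential map of $g'$ is a local
diffeomorphism on the ball of radius $r_0$. In these balls the pullbacks of $g'$
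and $g$ are uniformly positive and have uniform $C^{10}$-bounds, and the
exponential maps have uniform $C^{10}$-bounds. Define H\"older norms on $M$
by taking the supremum, over all orthonormal frames, of the H\"older norms in the
corresponding charts. These norms are $T$-invariant, so $\Av$ has norm at most
one. Fix $\alpha \in (0,1)$, and let $C_0^{l,\alpha}$ denote the
$C^{l,\alpha}$-vector fields with average zero. We identify vector fields and
$1$-forms using $g'$.

The operator ${\mathcal D} \xi = \dv_{g'}(\Lie_\xi g')$ is elliptic and
self-adjoint, and it commutes with $T$. Interior Schauder estimates in the charts
give
\[
\|\xi\|_{C^{3,\alpha}} \le C \left( \|{\mathcal D}\xi\|_{C^{1,\alpha}} +
\|\xi\|_{C^0} \right).
\]
If $\Av \xi = 0$ then by (\ref{poincare}) the last term can be absorbed on the
left. So ${\mathcal D}$ is injective on $C_0^{3,\alpha}$. By the Fredholm
alternative, ${\mathcal D} : C_0^{3,\alpha} \to C_0^{1,\alpha}$ is an isomorphism,
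and its inverse is uniformly bounded.

For small $\xi \in C_0^{3,\alpha}$ put $\psi_\xi(x) = \exp^{g'}_x(\xi(x))$ and
\[
F(\xi) = (1 - \Av) \, \dv_{g'} \left( \psi_\xi^* g \right) \in C_0^{1,\alpha}.
\]
In each chart, $\dv_{g'} (\psi_\xi^* g)$ is a function of the point and the $2$-jet
of $\xi$, with uniform $C^5$-bounds. So $F$ is $C^2$, with uniform bounds, on a
ball of uniform radius. Since $\dv_{g'} g' = 0$ and $g$ is $\epsilon$-close to
$g'$, we have
\[
\|F(0)\| \le C\epsilon, \qquad \|dF_0 - {\mathcal D}\| \le C\epsilon.
\]
The inverse function theorem gives a solution of $F(\xi) = 0$ with
$\|\xi\|_{C^{3,\alpha}} \le C\epsilon$.

The map $\psi = \psi_\xi$ is a local diffeomorphism homotopic to the identity.
Hence it is a one-sheeted covering. The first statement in (\ref{gaugeeqn})
follows from the bound on $\xi$. The equation $F(\xi) = 0$ says that
$\dv_{g'} \widehat{g}$ is $T$-invariant. As $\Lie_{X_a}$ commutes with $\dv_{g'}$,
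this gives the second statement.
\end{proof}

\begin{proposition} \label{oscillation}
Let $g$ be bounded and let $\epsilon$ be sufficiently small. Suppose that there is
an $\epsilon$-short action which is not exact. Then there is a $V \in E(g)$ with
$\Lie_V g \neq 0$ and
\begin{equation}
\|\Lie_V g\|_{-1} \le C \epsilon \, \|\Lie_V g\|.
\end{equation}
\end{proposition}
\begin{proof}
Take $\psi$ and $\widehat{g}$ from Lemma \ref{gauge}. As the action is not exact,
$\widehat{g}$ is not $T$-invariant. So
$\widehat{h} = \Lie_{X_a} \widehat{g}$ is nonzero for some $a$. It satisfies
$\Av \widehat{h} = 0$ and $\dv_{g'} \widehat{h} = 0$.

The $L^2$-products on symmetric $2$-tensors are related by
$\langle \cdot, w \rangle_{\widehat{g}} = \langle \cdot, Bw \rangle_{g'}$, where $B$
is a bundle endomorphism with $\|B - I\|_{C^1} \le C\epsilon$. Since $\Av$ is an
orthogonal projection for $g'$, (\ref{poincare}) gives
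\begin{equation} \label{first}
\langle \widehat{h}, w \rangle_{\widehat{g}} =
\langle \widehat{h}, Bw - \Av(Bw) \rangle_{g'} \le
C\epsilon \, \|\widehat{h}\| \, \|w\|_{H^1}.
\end{equation}
For any vector field $W \in H^1$ we have
$\langle \widehat{h}, \Lie_W g' \rangle_{g'} = 0$. Therefore
\begin{equation} \label{second}
\langle \widehat{h}, \Lie_W \widehat{g} \rangle_{\widehat{g}} =
\langle \widehat{h}, B \Lie_W \widehat{g} - \Lie_W g' \rangle_{g'} \le
C\epsilon \, \|\widehat{h}\| \, \|W\|_{H^1}.
\end{equation}
Put $X = \psi_* X_a$ and $h = \Lie_X g = \psi_* \widehat{h}$. The inequalities
(\ref{first}) and (\ref{second}) hold with $(h,g)$ in place of
$(\widehat{h},\widehat{g})$. In particular, $\|h\|_{-1} \le C\epsilon \|h\|$.

Write $X = V + W$, with $V \in E(g)$ and $W$ orthogonal to $E(g)$. Then
$\Lie_V g$ is orthogonal to $\Lie_W g$. By (\ref{second}) and Lemma \ref{low},
\[
\|\Lie_W g\|^2 = \langle h, \Lie_W g \rangle \le
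C\epsilon \, \|h\| \, \|\Lie_W g\|.
\]
So $\|\Lie_W g\| \le C\epsilon \|h\|$. For small $\epsilon$ it follows that
$\|\Lie_V g\| \ge \frac12 \|h\| > 0$, while
\[
\|\Lie_V g\|_{-1} \le \|h\|_{-1} + \|\Lie_W g\| \le C\epsilon \|h\|.
\]
This proves the proposition.
\end{proof}

Note that the estimate is relative to $\|\Lie_V g\|$, however small this may be
in comparison with $\epsilon \|V\|$.

\subsection{Contraction}

\begin{proposition} \label{contraction}
There are $C_0 > 1$ and $\epsilon_0 \in (0,1)$ with the following property. Let
$\{g(t)\}_{t \in [0,1/2]}$ be a Ricci flow on a closed manifold, with $g(0)$ bounded
and $|\nabla^l \Riem| \le A_l$ for all $l$. Then
\begin{equation}
Q(g(1/2)) \le C_0 \, Q(g(0)).
\end{equation}
If $\epsilon \le \epsilon_0$ and $g(0)$ has an $\epsilon$-short action which is not
exact, then
\begin{equation}
Q(g(1/2)) \le C_0 \, \epsilon \, Q(g(0)).
\end{equation}
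\end{proposition}
\begin{proof}
The metrics $g(t)$ have the same space ${\mathfrak k}$ of Killing fields
\cite{Kotschwar}. By (\ref{move}), $U$ is the identity on ${\mathfrak k}$. Put
$\overline{E} = E(g(0))/{\mathfrak k}$ and $m = \dim \overline{E}$. If $m = 0$ then
$Q(g(0)) = 1$, and Proposition \ref{oscillation} shows that all $\epsilon$-short
actions are exact. So we can assume that $m \ge 1$. Consider the following
quadratic forms on $\overline{E}$:
\begin{align*}
a_0(V) & = \min_{X \in {\mathfrak k}} \|V - X\|^2_{g(0)}, &
q_0(V) & = \|\Lie_V g(0)\|^2, \\
a_1(V) & = \min_{X \in {\mathfrak k}} \|UV - X\|^2_{g(1/2)}, &
q_1(V) & = \|\Lie_{UV} \, g(1/2)\|^2.
\end{align*}
The forms $a_0$ and $q_0$ are positive-definite, and $q_0 \le \theta^2 a_0$.
By (\ref{move}) and the choice of $\theta$,
\[
\|UV - X\|_{g(0)} \ge \|V - X\|_{g(0)} - C_1 \theta \sqrt{a_0(V)} \ge
\frac12 \sqrt{a_0(V)}
\]
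for all $X \in {\mathfrak k}$. Thus $a_1 \ge C^{-1} a_0$. In particular,
$U\overline{E}$ is an $m$-dimensional space of vector fields modulo
${\mathfrak k}$.

Take determinants in any basis of $\overline{E}$. By the definition of $Q$ and the
min-max principle,
\[
Q(g(0))^2 = \theta^{-2m} \, \frac{\det q_0}{\det a_0}, \qquad
Q(g(1/2))^2 \le \theta^{-2m} \prod_{i=1}^m \sigma_i(g(1/2))^2 \le
\theta^{-2m} \, \frac{\det q_1}{\det a_1}.
\]
Hence
\begin{equation} \label{ratio}
\frac{Q(g(1/2))^2}{Q(g(0))^2} \le C^m \, \frac{\det q_1}{\det q_0}.
\end{equation}
By (\ref{smooth}), every eigenvalue of $q_1$ relative to $q_0$ is at most $C$.
If there is an $\epsilon$-short action that is not exact, then by Proposition
\ref{oscillation} and (\ref{smooth}) the smallest eigenvalue is at most
$C\epsilon^2$. Since $m$ is bounded by Lemma \ref{low}, both statements follow
from (\ref{ratio}).
\end{proof}

\section{Symmetries of ancient solutions} \label{proofs}

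In this section we iterate Proposition \ref{contraction} along the sequence
$\{g_j\}$. We find that at most scales all short actions are exact, and from this we
deduce the theorems. We end with some consequences and examples.

\subsection{Exactness at most scales}

Let $g(\cdot)$ be a type-I ancient solution on a closed manifold. We decrease
$\epsilon_0$, if necessary, so that Lemma \ref{basic} applies for
$\epsilon \le \epsilon_0$. Let ${\mathcal B}_\epsilon$ be the set of $j$ for which
$g_j$ has an $\epsilon$-short action that is not exact.

\begin{proposition} \label{density}
For $\epsilon \le \epsilon_0$,
\begin{equation}
\limsup_{J \to \infty} \frac{\# ({\mathcal B}_\epsilon \cap [1,J])}{J} \le
\frac{\log C_0}{\log(1/\epsilon)}.
\end{equation}
\end{proposition}
\begin{proof}
Choose $j_0$ so that $g_j$ is bounded for $j \ge j_0$. Apply Proposition
\ref{contraction} to the flow from $g_{j+1}$ to $\frac12 g_j$, and use
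(\ref{scale}). This gives $Q(g_j) \le C_0 Q(g_{j+1})$, with an extra factor of
$\epsilon$ if $j+1 \in {\mathcal B}_\epsilon$. Since $Q(g_J) \le 1$, we obtain
\[
0 < Q(g_{j_0}) \le C_0^{J - j_0} \,
\epsilon^{\# ({\mathcal B}_\epsilon \cap (j_0,J])}.
\]
Take logarithms, divide by $J$ and let $J \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
Let $M'$ be the cover from Proposition \ref{cover}. Put
$\epsilon = \min(\epsilon_0, C_0^{-2})$. For all large $j$ there is an
$\epsilon$-short circle action on $(M',g_j)$. By Proposition \ref{density}, applied
on $M'$, it is exact for infinitely many $j$. For such a $j$ we get a nonzero Killing
field $X$ of $g_j$ with period one and $\sup |X|_{g_j} \le 2\epsilon$. It is a Killing
field of every $g(t)$. By Lemma \ref{basic} it has no zeros and generates a circle in
$Z(M')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
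For part 1, take $\epsilon$ as in the previous proof. By Proposition
\ref{simplyconnected} there is a $v_1 = v_1(n,K) > 0$ so that every bounded metric of
volume less than $v_1$, on a simply-connected $n$-manifold, has an $\epsilon$-short
action. Put $v_0 = v_1/C$, with $C$ from Lemma \ref{monotone}. If
$\liminf_{t \to -\infty} v(t) < v_0$ then $\vol(M,g_j) < v_1$ for all large $j$. As
before, one of the resulting actions is exact, and $k \ge 1$.

For part 2, fix $\eta \in (0,\frac12)$. Choose $\epsilon \le \epsilon_0$ so that
${\mathcal B}_\epsilon$ has upper density less than $\eta$. In the rest of the proof,
constants may depend on the solution and on $\eta$. We claim that
\begin{equation} \label{goodscales}
\inf_{j \notin {\mathcal B}_\epsilon} 2^{jk/2} \, v(-2^j) > 0.
\end{equation}
If not, there is a sequence $j_i \to \infty$ outside of ${\mathcal B}_\epsilon$ along
which $2^{j_i k/2} v(-2^{j_i}) \to 0$. Apply Proposition \ref{simplyconnected} to
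$(M,g_{j_i})$. For large $i$ the actions of $\R^{k'}/\Z^{k'}$ are $\epsilon$-short, and
hence exact. By Lemma \ref{basic}, the conjugated actions take values in $Z(M)$. In
particular, $k' \le k$.

The elements of period one form a lattice in the Lie algebra of $Z(M)$. So there is a
$c_1 > 0$ with $\sup |X|_{g(-1)} \ge c_1$ for every nonzero element $X$ of this
lattice. By Lemma \ref{maxprinciple}, $\sup |X|_{g_j} \ge c_1 2^{-j/2}$. The minimum in
(\ref{volume}) is therefore at least $\frac12 c_1 2^{-j_i/2}$, and
\[
v(-2^{j_i}) \ge c \, 2^{-j_i k'/2} \ge c \, 2^{-j_i k/2}.
\]
This is a contradiction, so (\ref{goodscales}) holds.

Since $\eta(1+2\eta) < 2\eta$, for large $J$ the interval $[J,(1+2\eta)J]$ contains an
integer $j \notin {\mathcal B}_\epsilon$. If $2^{J-1} \le |t| \le 2^J$ then Lemma
\ref{monotone} and (\ref{goodscales}) give
\[
v(t) \ge C^{-1} v(-2^j) \ge c \, |t|^{-(1+2\eta)k/2}.
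\]
As $\eta$ is arbitrary, (\ref{exponent}) follows.
\end{proof}

\subsection{Consequences}

\begin{corollary}
Given $n$ and $K$, there are only finitely many diffeomorphism types of closed
simply-connected $n$-manifolds that carry a type-I ancient solution with constant $K$
whose isometry group is finite or has semisimple identity component.
\end{corollary}
\begin{proof}
Here $k = 0$. For large $j$, the metric $g_j$ is bounded and has volume at least
$v_0/2$. Cheeger's finiteness theorem \cite{Cheeger} applies.
\end{proof}

\begin{corollary}
A type-I ancient solution on $S^3$ either has constant curvature or is invariant under
a circle action without fixed points.
\end{corollary}
\begin{proof}
The collapsed case is covered by Theorem \ref{intro1}. Otherwise Hamilton's
compactness theorem \cite{Hamilton95} gives a blowdown limit on $S^3$. By
(\ref{entropy}) the monotone function $\mu(g(t),|t|)$ is bounded as $t \to -\infty$. So
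the limit has constant entropy and is a shrinking soliton \cite{Perelman}. It has
constant positive curvature by \cite{Ivey}. Thus for each $c \in (0,\frac13)$, the
conditions $R > 0$ and $\Ric \ge cRg$ hold at arbitrarily negative times. They are
preserved by the flow \cite{Hamilton82}, so every $g(t)$ is Einstein.
\end{proof}

\subsection{Examples}

\begin{example}
The ancient Berger solution on $S^3$ is of type I, and its volume is comparable to $|t|$
as $t \to -\infty$ \cite{BKN}. The identity component of its isometry group is $U(2)$.
A product of $k$ copies has $n = 3k$ and $\dim Z(M) = k$, and its volume is comparable to
$|t|^k$. Hence (\ref{exponent}) is sharp for every $k$.
\end{example}

\begin{example}
A closed flat manifold is a collapsed type-I ancient solution. If its first Betti number
vanishes then it has no nonzero Killing fields. So the finite cover in Theorem
\ref{intro1} is needed.
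\end{example}

\begin{example} \label{k3}
A smooth cubic surface has a K\"ahler-Einstein metric of positive scalar curvature
\cite{Tian} and has no nonzero Killing fields. Take the product of the corresponding
shrinking solution with a static Ricci-flat $K3$ surface. This is an ancient solution on
a closed simply-connected $8$-manifold. Its curvature is bounded for $t \le -1$, and
$v(t)$ is a multiple of $|t|^{-2}$. Its isometry group is finite.
\end{example}

\begin{remark}
We do not show that the blowdown limits of a collapsed type-I solution are solitons, nor
that the sets ${\mathcal B}_\epsilon$ are finite. It would also be interesting to know
whether collapsed type-II solutions with nonnegative curvature operator always have a
continuous symmetry on the universal cover. In a cigar region the circle is not short
relative to the curvature scale, so Proposition \ref{contraction} does not apply.
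\end{remark}

\end{document}
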